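\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{qn}{Question}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\tR}{\widetilde{\mathbb R}}
\newcommand{\SWF}{\mathit{SWF}}
\newcommand{\BM}{\mathrm{BM}}

\begin{document}

\title[No fixed number of stabilizations is enough]{No fixed number of stabilizations is enough for contractible 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\ge1$, we construct a cork whose boundary involution extends smoothly after $n$ connected sums with $S^2\times S^2$, but not after $n-1$. It follows that there are homeomorphic contractible 4-manifolds which need exactly $n$ stabilizations to become diffeomorphic.
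\end{abstract}
\maketitle

\section{Introduction}

For a smooth oriented 4-manifold $M$, write $M^{(k)}=M\,\sharp\,k(S^2\times S^2)$ for its $k$-fold stabilization. Wall \cite{Wall} proved that homeomorphic closed simply-connected 4-manifolds have diffeomorphic $k$-fold stabilizations for large $k$, and Gompf \cite{Gompf} extended this to compact orientable 4-manifolds. Neither theorem says how large $k$ must be.

The question is closely tied to corks. A \emph{cork} is a pair $(C,\tau)$, where $C$ is a compact contractible 4-manifold and $\tau$ is an orientation-preserving diffeomorphism of $\partial C$ that does not extend to a diffeomorphism of $C$. By Freedman \cite{Freedman}, $\tau$ does extend to a homeomorphism. Kang \cite{Kang} found the first cork for which $\tau$ does not extend over $C^{(1)}$, and Guth and Kang \cite{GK} found infinitely many more. Kang asked whether a cork can survive two stabilizations, or any prescribed number of them \cite[Question 2]{Kang}. Two related problems have seen progress. Kang, Park, and Taniguchi \cite{KPT} found an exotic diffeomorphism that survives two stabilizations, and Guth \cite{Guth} and Auckly \cite{Auckly} found knotted surfaces that survive many internal stabilizations. To our knowledge, however, no exotic pair of compact orientable 4-manifolds was known to survive two stabilizations. We answer Kang's question for all $n$, and show that every positive integer occurs as the exact number of stabilizations needed.

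\begin{thm}\label{thm:main}
For every $n\ge1$, there is a cork $(C,\tau)$, with $\tau$ an involution, such that $\tau$ extends to a diffeomorphism of $C\,\sharp\,k(S^2\times S^2)$ if and only if $k\ge n$.
\end{thm}

As in \cite{Kang}, a construction of Akbulut and Ruberman \cite{AR} removes the dependence on the boundary marking.

\begin{cor}\label{cor:main}
For every $n\ge1$, there are homeomorphic compact contractible smooth 4-manifolds $W_1,W_2$, with diffeomorphic boundaries, such that $W_1\,\sharp\,k(S^2\times S^2)$ and $W_2\,\sharp\,k(S^2\times S^2)$ are diffeomorphic if and only if $k\ge n$.
\end{cor}

Stabilization multiplies the $\mathrm{Pin}(2)$-equivariant Bauer--Furuta invariant by an Euler class, a fact exploited by J.~Lin \cite{Lin}. The corresponding class squares to zero in involutive Heegaard Floer homology, which limits the method of \cite{Kang}, and it cubes to zero in $\mathrm{Pin}(2)$-equivariant homology. It is not nilpotent in $K$-theory, as Furuta's 10/8 theorem \cite{Furuta} shows. We use connective $K$-theory, together with Furuta's device of taking the trace of $j\in\mathrm{Pin}(2)$.

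The main difficulty is to find 3-manifolds whose Floer spectra detect high powers of this class. We use large surgeries on a fixed link. Up to a bounded error, their Heegaard Floer homology is governed by a function on $\R^k$ that has a peak at the origin, surrounded by a deep spherical valley. This description follows N\'emethi's lattice homology \cite{Nemethi} and the spectral sequence of Ozsv\'ath, Stipsicz, and Szab\'o \cite{OSS}; see \cite{DSS} for lattice models of Floer spectra. A parity argument then extracts the $\mathrm{Pin}(2)$-equivariant information we need, so no Floer spectrum has to be computed in full. As in \cite{Matveyev,Kang}, the boundary diffeomorphism exchanges two identical pieces.

The argument needs a nonempty boundary in an essential way, and it does not settle the closed case.

\begin{qn}
Does twisting along one of the corks of Theorem \ref{thm:main} ever change the diffeomorphism type of a closed simply-connected 4-manifold in a way that survives a stabilization?
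\end{qn}

\subsection*{Organization} Section \ref{sec:prelim} collects the tools from Floer theory and $K$-theory, and proves an estimate for surgeries on a fixed link. Section \ref{sec:ansatz} constructs the 4-manifolds. Section \ref{sec:obstruction} reduces the problem to two statements about $S^1$-equivariant cohomology. Section \ref{sec:proof} verifies these statements and proves Theorem \ref{thm:main} and Corollary \ref{cor:main}.

\section{Floer-theoretic preliminaries}\label{sec:prelim}

Ordinary homology and cohomology have coefficients in $\F=\Z/2$ unless we say otherwise. We grade $HF^-$ so that $HF^-(S^3)$ has top degree $0$.

\subsection{Seiberg--Witten Floer spectra}
Let $G=\mathrm{Pin}(2)=S^1\cup jS^1$. It acts on $\HH$ by multiplication and on $\tR$ by the sign of $G/S^1$. For a spectrum $E$, we write $\tilde E^*_G$ and $\tilde E^*_{S^1}$ for reduced Borel cohomology.

To a spin rational homology sphere $Y$, Manolescu \cite{Man03,Man14} associates a spectrum $\SWF(Y)$. It is a finite $G$-spectrum, formally desuspended by a rational multiple of $\HH$. To a disjoint union one associates the smash product. We use the following facts.

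\begin{itemize}
\item[(SW1)] The $S^1$-fixed point spectrum of $\SWF(Y)$ is $S^0$, and its inclusion gives a map $S^{b\HH}\to\SWF(Y)$ for some $b\in\mathbb Q$. If $Y$ has positive scalar curvature, then $\SWF(Y)=S^{(d(Y)/4)\HH}$, where $d(Y)$ is the correction term of the spin structure.
\item[(SW2)] A connected spin cobordism $W$ from $Y$ to $Y'$ with $b_1(W)=0$ induces a stable $G$-map
\[
\Psi_W:\Sigma^{-(\sigma(W)/16)\HH}\SWF(Y)\to\Sigma^{b^+(W)\tR}\SWF(Y').
\]
On $S^1$-fixed points it comes from a linear inclusion, so it has degree $\pm1$ on $G$-fixed points. The ends $Y,Y'$ may be empty or disconnected.
\item[(SW3)] The map $\Psi_W$ depends only on $W$ rel boundary, up to self-equivalences of $S^{b^+(W)\tR}$ and of the spectra of the individual boundary components. (These account for the choices of a basis of $H^+(W)$ and of spin identifications along the boundary.) Moreover, $\Psi_{W\sharp W'}=\Psi_W\wedge\Psi_{W'}$.
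\item[(SW4)] There is an isomorphism of graded $\F[U]$-modules $\tilde H^d_{S^1}(\SWF(-Y))\cong HF^-_{-d}(Y)$.
\end{itemize}

The connected sum formula is the gluing theorem of \cite{Man07,KLS}, applied along $S^3$. It is written there for $S^1$; for spin structures the constructions commute with $j$, as in \cite{Man14}. Fact (SW4) combines \cite{LM} with \cite{CGH,Taubes} (see also \cite{KLT}), and with \cite{CG,HR,Ramos} for absolute gradings. We use no naturality of this isomorphism.

\subsection{Connective $K$-theory}
Let $ku$ be connective complex $K$-theory, with Bott element $v$, and put $R=ku^*(BG)$. The representations $2\tR$ and $\HH$ are complex. Hence they have Thom isomorphisms and Euler classes $\omega\in R^2$ and $z\in R^4$. The class $z$ acts on $\tilde H^*_{S^1}$ as $U^2$. Let $\Z_2$ denote the 2-adic integers, and put $\varpi=\sqrt2$.

\begin{lem}\label{lem:chi}
The ring $R$ is concentrated in even degrees, and $v$ acts injectively on it. There is a ring homomorphism $\chi:R\to\Z_2[\varpi]$ with $\chi(z)=1$ and $\chi(v)=\chi(\omega)=\varpi$.
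\end{lem}
\begin{proof}
The fibration $\mathbb{RP}^2\to BG\to BSU(2)$ gives $H^*(BG;\Z)=\Z[z,\omega]/(2\omega,\omega^2)$, which is concentrated in even degrees. So the Atiyah--Hirzebruch spectral sequence collapses. This proves the first sentence. It also shows that each element of $R^d$ is a sum of integer multiples of monomials in $v,z,\omega$, convergent in the skeletal topology.

By \cite{AS}, $K^0(BG)$ is the completion of the representation ring at the augmentation ideal, and its skeletal topology is the adic one. That ideal is generated by the images $1-(\tR\otimes\mathbb C)$ and $2-\HH$ of $\omega$ and $z$. The element $j$ has trace $2$ on both. So this trace extends to a continuous homomorphism $\mathrm{tr}_j:K^0(BG)\to\Z_2$. For $a\in R^d$ with image $\bar a\in K^0(BG)$, set $\chi(a)=\varpi^{-d/2}\mathrm{tr}_j(\bar a)$. This is multiplicative and has the stated values. By continuity it takes values in $\Z_2[\varpi]$.
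\end{proof}

\begin{lem}\label{lem:degree}
Let $f:S^{b\HH}\to S^{2k\tR}$, with $b\in\Z$ and $k\ge0$, be a stable $G$-map of degree $\pm1$ on $G$-fixed points. Let $\lambda\in R$ correspond to $f^*(1)$ under the Thom isomorphisms. Then $\chi(\lambda)=\pm\varpi^k$.
\end{lem}
\begin{proof}
Represent $f$ by a map of representation spheres and restrict to $G$-fixed points. This gives $\lambda\,\omega^az^{b'}=\pm\omega^{a+k}z^{b''}$ for some $a,b',b''\ge0$. Now apply $\chi$, whose target is a domain.
\end{proof}

Fix an even integer $m\ge2$. To use mod 2 information, we pass to the $ku$-module
\[
E=ku/v^m\wedge_{ku}ku/2^m .
\]
It has a unital product $E\wedge_{ku}E\to E$, since each factor does \cite[Section 3]{Strickland}. We will not need associativity or commutativity.

\begin{lem}\label{lem:E}
The following statements hold.
\begin{enumerate}
\item The even part of $E^*(BG)$ is $R/(v^m,2^m)$. In particular, $\chi$ is defined on it modulo $\varpi^m$.
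\item If $Z$ is a $G$-space and $d\le-2m$, then $E^d_G(Z)=0$.
\item Let $X$ be a finite $S^1$-spectrum and $D\ge1$. Suppose that $z^D$ annihilates $\tilde H^e_{S^1}(X)$ whenever $e\equiv d\pmod2$ and $d\le e\le d+2m+4m^2D$. Then $z^{m^2D}$ annihilates $\tilde E^d_{S^1}(X)$.
\end{enumerate}
\end{lem}
\begin{proof}
By Lemma \ref{lem:chi}, $(ku/v^m)^*(BG)=R/v^m$, which is even. This gives (1). Refining the Postnikov tower gives a filtration of $E$ by $ku$-modules with $m^2$ layers, each of the form $\Sigma^{2i}H\F$ with $0\le i<m$. This gives (2). In (3), each multiplication by $z^D$ moves a class one step further into this filtration.
\end{proof}

\subsection{Surgeries on a fixed link}\label{subsec:lattice}
Let $L\subset S^3$ be an oriented link with $\ell$ components. Give it an integral framing whose linking matrix $\Lambda$ is nondegenerate, of signature $\sigma$. Fix a spin structure on the surgery $Y$, and let $\mathbf1_S\in\{0,1\}^\ell$ be the indicator vector of its characteristic sublink. The $\mathrm{Spin}^c$ structures on the trace that extend it have Chern classes $2\Lambda\xi$, where
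\[
\xi\in\Xi=\Z^\ell+\tfrac12\mathbf1_S .
\]
We regard $\Xi$ as the vertex set of a decomposition of $\R^\ell$ into unit cubes. Choose a constant $w_*$ such that
\[
w(\xi)=-\tfrac12\xi^T\Lambda\xi+w_*
\]
is integer-valued on $\Xi$. Let $\hat w:\R^\ell\to\R$ be the extension that is affine in each variable on each cube, and put $\Omega_t=\{\hat w\le t\}$. We regrade Floer homology by
\begin{equation}\label{eq:regrade}
\mathcal H^d=HF^-_{g-d}(Y),\qquad g=2w_*-\tfrac14(2\ell+3\sigma).
\end{equation}
Then $U$ has degree $2$ and the differential has degree $1$.

The link surgery formula of Manolescu and Ozsv\'ath \cite[Theorem 1.1]{MO}, with the absolute grading of \cite[Section 10]{Zemke}, computes $\mathcal H^*$ from a complex
\[
\mathcal C=\prod_{\square}\mathfrak A_\square .
\]
The product runs over the cubes of all dimensions, and we work with it one degree at a time. The factor indexed in \cite{MO} by $\mathbf s$ and a sublink $L'$ corresponds to a cube whose directions are the components of $L\setminus L'$. We let $U$ act as the variable $U_1$, so that $\mathcal C$ has no $U$-torsion. The differential maps $\mathfrak A_\square$ to itself and to the factors of the faces of $\square$. The following properties hold, and the finite lists in them depend only on $L$, not on the framing.
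\begin{itemize}
\item[(L1)] Up to a grading shift, $\mathfrak A_\square$ belongs to a finite list of complexes, each of which computes a large surgery on a sublink. So $H(\mathfrak A_\square)$ is the sum of a free module of rank one and its torsion submodule $T_\square$.
\item[(L2)] The map to a codimension-one face is an isomorphism on homology after inverting $U$. In each direction, at least one of the two face maps either is a quasi-isomorphism or belongs to a finite list.
\item[(L3)] For a vertex $\xi$, the module $H(\mathfrak A_\xi)$ is free on a generator of degree $2w(\xi)$.
\end{itemize}
In (L2), the face map $\Phi^{\pm L_i}_{\mathbf s}$ is a quasi-isomorphism when $\pm s_i$ is large, and there are only finitely many different maps with $s_i$ bounded.

The next proposition says that the sets $\Omega_t$ control Floer homology up to an error independent of the framing. We write $H^{\BM}_*$ for Borel--Moore homology, and set $\mathcal C/U^\infty=\mathcal C$ and $\Omega_{-\infty}=\emptyset$.

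\begin{prop}\label{prop:lattice}
There is an integer $D\ge1$, depending only on $L$, with the following property. Let $d\in\Z$ and $q\in\{1,2,\dots,\infty\}$. Suppose that
\[
H^{\BM}_i(\Omega_t,\Omega_{t-q})=0
\]
for all $i\equiv d\pmod2$ and all integers $t$ with $d\le2t\le d+2D$. Then $U^D$ annihilates $H^d(\mathcal C/U^q)$.
\end{prop}
\begin{proof}
Let $e_\square$ generate $H(\mathfrak A_\square)/T_\square$, and write its degree as $2w'(\square)-\dim\square$. By (L2), the map to a codimension-one face $\square'$ sends $e_\square$ to $U^{w'(\square)-w'(\square')}e_{\square'}$. By (L3), $w'$ agrees with $w$ on vertices, so it is integer-valued.

Choose $D_0$, depending only on $L$, such that $U^{D_0}$ kills every $T_\square$, and such that the exponent above is at most $D_0$ for one of the two faces in each direction. Passing to faces repeatedly gives
\begin{equation}\label{eq:weights}
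\max_{\xi}w(\xi)\le w'(\square)\le\max_\xi w(\xi)+\ell D_0,
\end{equation}
where $\xi$ runs over the vertices of $\square$. Let $F_t$ be the union of the cubes with $w'\le t$. Then $F_t\subset\Omega_t$.

We next construct a map in the other direction. Write the $i$th coordinate of $\xi\in\R^\ell$ as $a+\theta$, where $a$ is the $i$th coordinate of a vertex and $0\le\theta\le1$. Let $\delta_i$ be the derivative of $\hat w$ at $\xi$ in the $i$th direction along $[a,a+1]$. It depends continuously on the other coordinates. Define $\Pi(\xi)$ by replacing, in every coordinate, $\theta$ with
\[
\begin{cases}
\max\{0,\,1-\delta_i(1-\theta)\}&\text{if }\delta_i\ge1,\\
\theta&\text{if }|\delta_i|\le1,\\
\min\{1,\,|\delta_i|\theta\}&\text{if }\delta_i\le-1.
\end{cases}
\]
The map $\Pi$ is continuous and sends each cube to itself. If $\xi'$ is a vertex of the smallest cube containing $\Pi(\xi)$, then $\delta_i(\xi'_i-\xi_i)\le1$ for all $i$. Hence
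\[
w(\xi')=\hat w(\xi)+\sum_i\delta_i(\xi_i'-\xi_i)-\sum_{i<i'}\Lambda_{ii'}(\xi'_i-\xi_i)(\xi'_{i'}-\xi_{i'})
\le\hat w(\xi)+\ell+\sum_{i<i'}|\Lambda_{ii'}|.
\]
By \eqref{eq:weights}, we get $\Pi(\Omega_t)\subset F_{t+D_1}$, where $D_1=\ell D_0+\ell+\sum_{i<i'}|\Lambda_{ii'}|$ depends only on $L$. The straight-line homotopy from $\Pi$ to the identity is proper and preserves every $F_t$. Therefore the map
\begin{equation}\label{eq:factor}
H^{\BM}_i(F_t,F_{t-q})\to H^{\BM}_i(F_{t+D_1},F_{t+D_1-q})
\end{equation}
induced by inclusion factors through $H^{\BM}_i(\Omega_t,\Omega_{t-q})$.

Now filter $\mathcal C/U^q$ by the dimension of cubes. The resulting spectral sequence has $\ell+1$ columns, and its first page is $\prod_\square H(\mathfrak A_\square/U^q)$. This page has the subcomplexes $\mathcal K_1\subset\mathcal K_2$, where $\mathcal K_2=\prod_\square H(\mathfrak A_\square)/U^q$ and $\mathcal K_1$ is the image of $\prod_\square T_\square$. Both $\mathcal K_1$ and the quotient of the page by $\mathcal K_2$ are killed by $U^{D_0}$.

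In column $i$ and degree $2t-i$, the complex $\mathcal K_2/\mathcal K_1$ is the product of the lines spanned by $U^{t-w'(\square)}e_\square$, over the $i$-cubes with $t-q<w'(\square)\le t$. So its homology there is $H^{\BM}_i(F_t,F_{t-q})$, and $U^{D_1}$ acts by \eqref{eq:factor}.

Take $D=(\ell+1)(2D_0+D_1)+\ell$. The hypothesis shows that \eqref{eq:factor} vanishes whenever $2t-i$ has the parity of $d$ and lies in $[d,d+2(D-\ell)]$. So multiplication by $U^{2D_0+D_1}$ moves a class of $H^d(\mathcal C/U^q)$ one step down the filtration, and we may repeat this $\ell+1$ times.
\end{proof}

\section{An ansatz for Theorem \ref{thm:main}}\label{sec:ansatz}

Fix an even integer $m\ge2$. We will construct a simply-connected 4-manifold with a boundary diffeomorphism that survives $m-2$ stabilizations. The order in which the parameters are chosen matters.

The integral of $|u\cdot x|$ over $u\in S^{m-1}$ is a constant multiple of the Euclidean norm $|x|$. Approximate it by a Riemann sum with rational vectors, and multiply by a large even common denominator. We obtain vectors $a_1,\dots,a_r\in(2\Z)^m$ and a positive integer $c$, with $c^2\ge10m$, such that
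\begin{equation}\label{eq:norm}
c|x|\le\|x\|\le\tfrac{11}{10}c|x|,\qquad\text{where }\|x\|=\tfrac12\sum_{i=1}^r|a_i\cdot x|.
\end{equation}

Start with an unlink $L_0=B_1\cup\dots\cup B_m\cup J_1\cup\dots\cup J_r$. Add components $A_1,\dots,A_m$ with
\[
\mathrm{lk}(A_k,A_{k'})=0\ \ (k\ne k'),\qquad\mathrm{lk}(A_k,B_{k'})=\delta_{kk'},\qquad\mathrm{lk}(A_k,J_i)=(a_i)_k .
\]
Put $L_k=L_0\cup A_1\cup\dots\cup A_k$. Let $L^+$ be the union of $L_m$ with a small positively oriented meridian of each of its components.

Let $D$ be the largest of the constants that Proposition \ref{prop:lattice} gives for $L_1,\dots,L_m,L^+$, and put $\kappa=m+m^3D$. Choose a positive multiple $K$ of $4$ such that
\begin{equation}\label{eq:p}
p:=c^2K/4\ge10\kappa .
\end{equation}
Then choose a sufficiently large odd integer $N$, and finally a sufficiently large even integer $N'$. The conditions on $N$ and $N'$ appear below and in the proof of Proposition \ref{prop:compute}.

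Give $A_k$ the framing $0$, give $B_k$ the framing $K$, and give $J_i$ the framing $-N$. Give the meridians of the $J_i$ the framing $-N'-1$, and the other meridians the framing $-N'$. Let $Y_k$ and $Y^+$ be the surgeries on $L_k$ and $L^+$.

The sublink $J_1\cup\dots\cup J_r$ is characteristic in each of these links. It defines spin structures on $Y_k$ and $Y^+$, which extend over the 2-handle cobordisms
\[
Y_0\xrightarrow{V_1}Y_1\xrightarrow{V_2}\cdots\xrightarrow{V_m}Y_m\xrightarrow{\ V\ }Y^+ .
\]
The rational intersection form of $V_1\cup\dots\cup V_m$ is $x\mapsto\frac1N\sum_i(a_i\cdot x)^2-\frac1K|x|^2$. We require that
\begin{equation}\label{eq:definite}
\frac1N\sum_i(a_i\cdot x)^2\le\frac{|x|^2}{2K}\qquad\text{for all }x\in\R^m,
\end{equation}
so that this form is negative definite. For large $N'$, the cobordism $V$ is negative definite as well. In particular, $Y_0,\dots,Y_m,Y^+$ are rational homology spheres. The cobordism $V$ is simply-connected, because the meridians normally generate $\pi_1(Y_m)$.

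The manifold $Y_0$ is a connected sum of lens spaces. Its reverse $-Y_0$ bounds the boundary sum $W_0$ of $m$ disk bundles over $S^2$ of Euler number $-K$ and $r$ linear plumbings of $N-1$ spheres of square $-2$. This filling is simply-connected, spin, and negative definite, and it induces the given spin structure. Put
\[
W=W_0\cup-(V_1\cup\dots\cup V_m).
\]
Then $W$ is simply-connected and spin, with $\partial W=-Y_m$, $b^+(W)=m$, and $\sigma(W)=-r(N-1)$.

Finally, consider the interior connected sum
\[
M=W\,\sharp\,V,\qquad\partial M=(-Y_m)\sqcup(-Y_m)\sqcup Y^+ .
\]
Let $\tau_M$ be the involution of $\partial M$ that exchanges the two copies of $-Y_m$ and fixes $Y^+$ pointwise.

\begin{thm}\label{thm:explicit}
The involution $\tau_M$ does not extend to a diffeomorphism of $M^{(m-2)}$.
\end{thm}

\section{Obstruction from connective $K$-theory}\label{sec:obstruction}

For each of the links $L_k$ and $L^+$, with $\ell$ components, put $\nu=(rN+2m-\ell)/16$. Using the appropriate $\nu$ in each case, define
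\[
X_k=\Sigma^{-\nu\HH}\SWF(-Y_k),\qquad X^+=\Sigma^{-\nu\HH}\SWF(-Y^+).
\]
The manifold $Y_0$ has positive scalar curvature, and $d(-Y_0)=(m+r(N-1))/4$. So $X_0=S^0$ by (SW1). Each further 2-handle has signature $-1$ and lowers $\nu$ by $1/16$. Viewing $V_k$ as a cobordism from $-Y_k$ to $-Y_{k-1}$, and $V$ as one from $-Y^+$ to $-Y_m$, we get maps of finite $G$-spectra
\[
X^+\xrightarrow{\Psi_V}X_m\to\dots\to X_0=S^0,\qquad\Psi_W:S^0\to\Sigma^{m\tR}X_m .
\]
Let $\phi_k\in\widetilde{ku}{}^0_G(X_k)$ and $\phi^+\in\widetilde{ku}{}^0_G(X^+)$ be the pullbacks of $1$. We use the same letters for their images in $E$-cohomology. We will also need the unit spheres
\[
P=S(p\HH),\qquad Q_k=S(k\tR),\qquad Q=Q_m .
\]
The Euler classes in the Gysin sequences of $P$ and $Q$ are $z^p$ and $\omega^{m/2}$.

The obstruction needs only the following two conditions, which do not involve $j$.
\begin{itemize}
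\item[(A)] For $1\le k\le m$, the class $z^D$ annihilates $\tilde H^d_{S^1}(P_+\wedge X_k)$ whenever $d\equiv k-1\pmod2$ and $m\le d\le2p$.
\item[(B)] The class $z^D$ annihilates $\tilde H^d_{S^1}(X^+)$ whenever $d\le-6p$.
\end{itemize}

\begin{lem}\label{lem:shell}
If \textup{(A)} holds, then $z^\kappa\phi_m$ pulls back to zero in $\tilde E^*_G((P\times Q)_+\wedge X_m)$.
\end{lem}
\begin{proof}
Put $\kappa_k=m+km^2D$, so that $\kappa_m=\kappa$. We show by induction that $z^{\kappa_k}\phi_k$ vanishes on $(P\times Q_k)_+\wedge X_k$. For $k=0$ there is nothing to prove, since $Q_0$ is empty.

Assume the claim for $k-1$. Pulling back along $X_k\to X_{k-1}$, we see that $z^{\kappa_{k-1}}\phi_k$ vanishes on $(P\times Q_{k-1})_+\wedge X_k$. The cofiber of $(Q_{k-1})_+\to(Q_k)_+$ is $G_+\wedge_{S^1}S^{k-1}$. So the pullback of $z^{\kappa_{k-1}}\phi_k$ to $(P\times Q_k)_+\wedge X_k$ comes from
\[
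\tilde E^d_{S^1}(P_+\wedge X_k),\qquad d=4\kappa_{k-1}-k+1 .
\]
Here $d\equiv k-1\pmod 2$ and $d\ge m$, while $d+2m+4m^2D\le6\kappa\le2p$. By (A) and Lemma \ref{lem:E}(3), this group is annihilated by $z^{m^2D}$.
\end{proof}

\begin{lem}\label{lem:torsion}
If \textup{(B)} holds, then $z^{m^3D}$ annihilates $\tilde E^d_G(Q_+\wedge X^+)$ for all $d\le m+8\kappa-8p$.
\end{lem}
\begin{proof}
Filter $Q$ by the spheres $Q_k$. The $m$ layers contribute the groups $\tilde E^{*-k+1}_{S^1}(X^+)$. Apply Lemma \ref{lem:E}(3) to them one at a time. Every ordinary cohomology group that occurs has degree at most
\[
d+2m+4m^3D\le12\kappa-8p\le-6p,
\]
so (B) applies to it.
\end{proof}

\begin{prop}\label{prop:obstruction}
If \textup{(A)} and \textup{(B)} hold, then $\tau_M$ does not extend to a diffeomorphism of $M^{(m-2)}$.
\end{prop}
\begin{proof}
Write $X=X_m$. Let $V^*$ denote pullback by $\Psi_V$. Let $W^*$ denote the Thom isomorphism followed by pullback by $\Psi_W$; it raises degree by $m$.

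By Lemma \ref{lem:shell} and the two Gysin sequences, there are classes
\[
u\in\tilde E^{4\kappa-m}_G(P_+\wedge X),\qquad u'\in\tilde E^{4\kappa-4p}_G(Q_+\wedge X)
\]
such that
\begin{equation}\label{eq:u}
\omega^{m/2}u=z^\kappa\phi_m\quad\text{on }P_+\wedge X,\qquad z^pu'=z^\kappa\phi_m\quad\text{on }Q_+\wedge X.
\end{equation}

We first evaluate these classes on $W$. The class $W^*u'$ lies in
\begin{equation}\label{eq:zero}
E_G^{4\kappa-4p+m}(Q)=0,
\end{equation}
where the vanishing follows from \eqref{eq:p} and Lemma \ref{lem:E}(2). The same two facts and the Gysin sequence show that $E^d(BG)\to E^d_G(P)$ is an isomorphism for $d\le4\kappa+m$. So by Lemma \ref{lem:E}(1), $W^*u$ is the image of some $\rho\in R^{4\kappa}$, and \eqref{eq:u} gives $\omega^{m/2}\rho=z^\kappa W^*\phi_m$ in $E^*(BG)$. Lemma \ref{lem:degree} gives $\chi(W^*\phi_m)=\pm\varpi^{m/2}$. Hence
\[
\varpi^{m/2}\chi(\rho)\equiv\pm\varpi^{m/2}\pmod{\varpi^m},
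\]
and so $\chi(\rho)$ is a unit.

Now put $Z=(S^4)^{(m-2)}$. Let $\lambda\in R^{m-2}$ be the class determined by $\Psi_Z:S^0\to S^{(m-2)\tR}$. By Lemma \ref{lem:degree}, $\chi(\lambda)=\pm\varpi^{m/2-1}$. By (SW3), the invariant of $M^{(m-2)}$ is
\[
\Psi=\Psi_Z\wedge\Psi_W\wedge\Psi_V:X^+\to\Sigma^{(2m-2)\tR}X\wedge X .
\]
Consider the product $u\times u'\in\tilde E^*_G((P\times Q)_+\wedge X\wedge X)$. Since the product on $E$ is $ku$-bilinear and unital, the Thom isomorphism and $\Psi$ send this class to
\[
\lambda\,(W^*u\times V^*u')=\lambda\rho\,V^*u'\in\tilde E^*_G((P\times Q)_+\wedge X^+).
\]

Suppose that $\tau_M$ extends. The extension preserves the unique spin structure. So $\Psi$ agrees with its composite with the exchange of the two factors $X$, up to the self-equivalences allowed in (SW3). If we pull back $u\times u'$ by that composite, then $\Psi_W$ is paired with $u'$, or with its image under a self-equivalence of $X$. The result is zero by \eqref{eq:zero}. Therefore $\lambda\rho\,V^*u'$ vanishes on $(P\times Q)_+\wedge X^+$.

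The Gysin sequence of $P$ now gives
\[
\lambda\rho\,V^*u'=z^pu'',\qquad u''\in\tilde E_G^{m-2+8\kappa-8p}(Q_+\wedge X^+).
\]
Multiplying by $z^p$ and using \eqref{eq:u}, we obtain $\lambda\rho z^\kappa\phi^+=z^{2p}u''$. By Lemma \ref{lem:torsion}, it follows that $z^s\lambda\rho\,\phi^+=0$ on $Q_+\wedge X^+$ for some $s\ge0$.

Restrict this equation along the map $S^{b\HH}\to X^+$ of (SW1). By Lemma \ref{lem:degree}, $\phi^+$ restricts to a class $\epsilon\in R$ with $\chi(\epsilon)=\pm1$. Thus $z^s\lambda\rho\epsilon$ vanishes in $E_G^*(Q)$. By the Gysin sequence of $Q$, it is a multiple of $\omega^{m/2}$ in the even part of $E^*(BG)$. Applying $\chi$, we find that $\varpi^{m/2-1}$ times a unit is divisible by $\varpi^{m/2}$ in $\Z_2[\varpi]/(\varpi^m)$. This is a contradiction.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{prop}\label{prop:compute}
If $N$ is sufficiently large, and $N'$ is sufficiently large in terms of $N$, then \textup{(A)} and \textup{(B)} hold.
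\end{prop}
\begin{proof}
We apply Section \ref{subsec:lattice} with $w_*=-rN/8$. For each of our links the linking matrix has $b^+=m$, so $\sigma=2m-\ell$. Then \eqref{eq:regrade} gives $g=-4\nu-m$. By (SW4), the corresponding spectrum $X=X_k$ or $X^+$ satisfies
\begin{equation}\label{eq:shift}
\tilde H^d_{S^1}(X)\cong\mathcal H^{d-m}.
\end{equation}

\emph{Step 1: the function $\hat w$ for $L_k$, $1\le k\le m$.} Use coordinates $\xi=(x,\eta,y)\in\R^k\times\R^m\times\R^r$ for the components $A$, $B$, and $J$, and view $\R^k$ as a subspace of $\R^m$. The vertices have integral $x,\eta$ and have $y_i\in\Z+\frac12$. The function $w$ is integer-valued on them, because $K$ and the $a_i$ are even.

Let $\gamma$ be the piecewise linear interpolation of $s^2/2$ at $\Z$. Let $\beta$ be that of $(s^2-\frac14)/2$ at $\Z+\frac12$. Both are convex and lie above the parabolas they interpolate. We have
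\[
\hat w=N\sum_i\beta(y_i)-\sum_iy_i\,(a_i\cdot x)-K\sum_{b=1}^m\gamma(\eta_b)-\eta\cdot x .
\]
This is concave in $\eta$. Its maximum over $\eta$ is
\[
w_0(x,y)=N\sum_i\beta(y_i)-\sum_iy_i\,(a_i\cdot x)+h(x),\qquad h(x)=\sum_{b=1}^m\max_{e\in\Z}\Bigl(ex_b-\frac{Ke^2}2\Bigr).
\]
The function $h$ is convex, $h(0)=0$, and
\begin{equation}\label{eq:h}
\frac{|x|^2}{2K}-\frac{mK}8\le h(x)\le\frac{|x|^2}{2K}.
\end{equation}
By \eqref{eq:definite}, $w_0$ is bounded below by a positive definite quadratic form minus a constant. It is convex in $y$, and its minimum over $y$ is
\[
w_1(x)=h(x)-\sum_i\psi(a_i\cdot x),\qquad\psi(s)=\max_{y\in\Z+\frac12}\Bigl(ys-\frac N2\bigl(y^2-\tfrac14\bigr)\Bigr).
\]
We have $\psi(s)=|s|/2$ for $|s|\le N$, and $|s|/2\le\psi(s)\le|s|/2+s^2/2N$ for all $s$.

Put $f(x)=h(x)-\|x\|$. By \eqref{eq:definite} and \eqref{eq:h},
\[
\frac{|x|^2}{4K}-\frac{mK}8-\|x\|\le w_1(x)\le f(x).
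\]
So $\{w_1\le2p\}$ lies in a ball that does not depend on $N$. Take $N$ so large that every $|a_i\cdot x|$ is at most $N$ on this ball. Then $\{w_1\le t\}=\{f\le t\}$ for all $t\le2p$.

\emph{Step 2: the sublevel sets.} The function $f$ vanishes at $0$ and is convex along every ray from $0$. By \eqref{eq:norm} and \eqref{eq:h}, on the sphere $|x|=cK$ we have
\[
f\le c^2K/2-c^2K=-2p .
\]
For $t\ge0$, the set $\{f\le t\}$ is therefore star-shaped. For $-2p\le t<0$, it meets each ray in an interval that misses $0$ and contains the point at distance $cK$. So it deformation retracts onto that sphere. Consequently, for $0\le t<2p$, the pair $(\{f\le t\},\{f\le t-2p\})$ has homology only in degree $k$.

The projection $\{w_0\le t\}\to\{w_1\le t\}$ is a surjection of compact semialgebraic sets with convex fibers, so it is an isomorphism on homology. Similarly, forgetting $\eta$ maps the open set $\{\hat w>t\}$ onto $\{w_0>t\}$ with convex fibers, so it is a homotopy equivalence. Alexander duality in $\R^\ell$ and in $\R^{\ell-m}$ now gives, for $s<t$,
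\begin{align*}
H^{\BM}_i(\Omega_t,\Omega_s)&\cong H^{\ell-i}(\{\hat w>s\},\{\hat w>t\})\\
&\cong H^{\ell-i}(\{w_0>s\},\{w_0>t\})\cong H_{i-m}(\{w_1\le t\},\{w_1\le s\}).
\end{align*}
We conclude that
\begin{equation}\label{eq:window}
H^{\BM}_i(\Omega_t,\Omega_{t-2p})=0\qquad\text{for }0\le t<2p\text{ and }i\ne k+m .
\end{equation}

\emph{Step 3: proof of \textup{(A)}.} Let $d\equiv k-1\pmod2$ and $m\le d\le2p$. Apply Proposition \ref{prop:lattice} with $q=2p$ in the degrees $d-m$ and $d-m+2D$. The values of $t$ involved satisfy $0\le2t\le2p+4D<4p$, and the values of $i$ have parity opposite to $k+m$. So the hypothesis holds by \eqref{eq:window}. Hence $U^D$ annihilates $H^*(\mathcal C/U^{2p})$ in both degrees.

By \eqref{eq:shift} and the Gysin sequence, $\tilde H^*_{S^1}(P_+\wedge X_k)$ and $H^{*-m}(\mathcal C/U^{2p})$ are both extensions of the kernel of $U^{2p}$ on $\mathcal H$ by its cokernel, with the same degree shifts. Thus $z^D=U^{2D}$ annihilates $\tilde H^d_{S^1}(P_+\wedge X_k)$.

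\emph{Step 4: proof of \textup{(B)}.} Take $k=m$. By \eqref{eq:norm}, \eqref{eq:h}, and $c^2\ge10m$,
\[
\min w_0=\min f\ge-\frac{121}{200}c^2K-\frac{mK}8\ge-\Bigl(\frac{242}{100}+\frac1{20}\Bigr)p>-\frac52p .
\]
Let $\zeta$ denote the coordinates of the meridians. The function for $L^+$ is
\[
\hat w^+(\xi,\zeta)=\hat w(\xi)+\sum_bN_b\gamma(\zeta_b)-\zeta\cdot\xi,\qquad N_b\in\{N',N'+1\},
\]
which is again concave in $\eta$. Given $(x,y)$, choose $\eta$ maximizing $\hat w$, so that $|\eta_b|\le|x_b|/K+1$. For this $\xi=(x,\eta,y)$ and every $\zeta$,
\[
\hat w^+(\xi,\zeta)\ge w_0(x,y)-\frac{|\xi|^2}{2N'} .
\]
Since $w_0$ grows quadratically and does not depend on $N'$, the right side exceeds $-\frac52p$ for all $(x,y)$ once $N'$ is large.

So for $t\le-\frac52p$, forgetting $\eta$ maps $\{\hat w^+>t\}$ onto all of $\R^{\ell-m}$, with convex fibers. This set is therefore contractible, and Alexander duality gives $H^{\BM}_*(\Omega_t)=0$. Now let $d\le-6p$, and apply Proposition \ref{prop:lattice} with $q=\infty$ in degree $d-m$. The values of $t$ involved satisfy $2t\le-6p+2D\le-5p$. By \eqref{eq:shift}, this proves (B).
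\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:explicit}]
Combine Propositions \ref{prop:obstruction} and \ref{prop:compute}.
\end{proof}

To obtain contractible manifolds, we use the cork theorem of Curtis, Freedman, Hsiang, and Stong \cite{CFHS} and Matveyev \cite{Matveyev}. Let $M_0,M_1$ be compact simply-connected 4-manifolds that are smoothly $h$-cobordant rel boundary.
\begin{itemize}
\item[(C1)] There is a contractible sub-$h$-cobordism, with contractible ends $C_i\subset\operatorname{int}M_i$, whose complement is a product. In particular, $M_1$ is obtained rel boundary from $M_0$ by replacing $C_0$ with $C_1$.
\item[(C2)] Suppose that $\partial M_0$ is a homology sphere, and that the $h$-cobordism is built from algebraically cancelling 2- and 3-handles. Then the sub-$h$-cobordism can be chosen to contain all these handles. It can also be chosen so that $M_1$ is obtained rel boundary from $M_0$ by twisting an embedded copy of $C_0\natural C_1$ by the involution that exchanges the two summands of its boundary.
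\end{itemize}
For (C2), see the proof of the Relative Involutory Cork Theorem in \cite[Section 1]{MS}.

\begin{lem}\label{lem:contractible}
For every even $m\ge4$, there are compact contractible 4-manifolds $Z_0,Z_1$ with identified boundaries such that $Z_0^{(k)}\cong Z_1^{(k)}$ rel boundary for some $k$, but for no $k\le m-3$.
\end{lem}
\begin{proof}
We first make the boundary of $M$ connected. Join an interior point to the three boundary components by disjoint arcs, whose endpoints in the two copies of $-Y_m$ correspond under $\tau_M$. Let $H$ be a regular neighborhood of the union of $\partial M$ and these arcs. The involution $\tau_M$ extends to a diffeomorphism of $H$, because isotopies of $S^3$ act transitively on ordered triples of disjoint oriented embedded balls.

Let $M'$ be the closure of $M\setminus H$, stabilized once. It is simply-connected and spin, and its boundary is the rational homology sphere $(-Y_m)\sharp(-Y_m)\sharp Y^+$. The diffeomorphism of $H$ restricts to a diffeomorphism $\tau'$ of $\partial M'$ that preserves the spin structure. By Theorem \ref{thm:explicit}, $\tau'$ does not extend over $M'^{(k)}$ for $k\le m-3$.

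The lattice $T=H_2(M';\Z)$ is even and has a hyperbolic summand. Its discriminant group is $H_1(\partial M';\Z)$. The discriminant quadratic form is determined by the spin structure on $\partial M'$, so $\tau'$ preserves it. The lattice $T$ is indefinite, and its rank exceeds the minimal number of generators of the discriminant group by at least two. For such a lattice, every automorphism of the discriminant form is induced by an isometry \cite[Theorem 1.14.2]{Nikulin}. Since $\partial M'$ is a rational homology sphere, the existence of such an isometry implies that $\tau'$ extends to a homeomorphism of $M'$ \cite[Theorem 0.7 and Proposition 0.8]{Boyer}.

Let $M''$ be $M'$ with its boundary marking changed by $\tau'$. The homeomorphism makes $M'\times I$ a topological $h$-cobordism rel boundary from $M'$ to $M''$. The obstruction to smoothing it rel boundary \cite{KS} lies in
\[
H^4(M'\times I,\partial;\Z/2)\cong H_1(M';\Z/2)=0 .
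\]
So (C1) applies. Let $Z_0,Z_1$ be the ends of the contractible sub-$h$-cobordism. They are stably diffeomorphic rel boundary by Wall's argument \cite{Wall}. If $Z_0^{(k)}\cong Z_1^{(k)}$ rel boundary, then $\tau'$ extends over $M'^{(k)}$, so $k\ge m-2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Lemma \ref{lem:contractible} with $m\ge n+3$. Let $s$ be the least integer for which there is a diffeomorphism $F:Z_0^{(s)}\to Z_1^{(s)}$ rel boundary. Then $s\ge n+1\ge2$. Every isometry of the intersection form of $(S^4)^{(s)}$ is realized by a diffeomorphism \cite[Theorem 2]{WallDiff}, which we may take to fix a ball. So we may assume that $F$ matches the standard bases of $H_2$.

Put $M_i=Z_i^{(s-n)}$. Then $M_0^{(k)}\cong M_1^{(k)}$ rel boundary if and only if $k\ge n$. Attach $n$ trivial 2-handles to $M_0\times I$, so that the new end is $M_0^{(n)}$ and the belt spheres are the first factors of the last $n$ summands. Identify this end with $M_1^{(n)}$ by $F$, and attach $n$ 3-handles along the second factors of the last $n$ summands. These handles cancel algebraically. The result is an $h$-cobordism rel boundary from $M_0$ to $M_1$ with $n$ handles of index 2 and $n$ of index 3.

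Take $C_0,C_1$ as in (C2). Let $C=C_0\natural C_1$, and let $\tau$ be the involution of its boundary. If $\tau$ extends over $C^{(k)}$, then $M_0^{(k)}\cong M_1^{(k)}$ rel boundary, so $k\ge n$.

Conversely, the middle level of the sub-$h$-cobordism is spin, and it is obtained from each $C_i$ by surgery on $n$ circles. Hence $C_0^{(n)}\cong C_1^{(n)}$ rel boundary. Using the same $n$ stabilizations twice, we get diffeomorphisms rel boundary
\[
(C_0\natural C_1)^{(n)}\cong(C_1\natural C_1)^{(n)}\cong(C_1\natural C_0)^{(n)} .
\]
So $\tau$ extends over $C^{(n)}$, and hence over $C^{(k)}$ for all $k\ge n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Let $(C,\tau)$ be as in Theorem \ref{thm:main}. The proof of \cite[Theorem A]{AR} constructs a homology cobordism $T$ from $\partial C$ to a 3-manifold $\Sigma$ with the following properties.
\begin{itemize}
\item There is a cobordism $T'$ such that $T\cup_\Sigma T'\cong\partial C\times I$.
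\item Every diffeomorphism of $\Sigma$ extends to a diffeomorphism of $T$ that is the identity on $\partial C$.
\item The manifolds $W_1=C\cup T$ and $W_2=C\cup_\tau T$ are contractible.
\end{itemize}
The manifolds $W_1$ and $W_2$ are homeomorphic by \cite{Freedman}. For $k\ge n$, an extension of $\tau$ over $C^{(k)}$ gives $W_1^{(k)}\cong W_2^{(k)}$.

Conversely, suppose that $W_1^{(k)}\cong W_2^{(k)}$. By the second property, we may assume that the diffeomorphism is the identity on $\Sigma$. Gluing $T'$ to both sides then shows that $\tau$ extends over $C^{(k)}$. Hence $k\ge n$.
\end{proof}

\end{document}
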